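\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Bin}{\operatorname{Bin}}
\newcommand{\GHP}{\mathrm{GHP}}
\newcommand{\GP}{\mathrm{GP}}

\title{The duration and shape of critical epidemics\\ on random graphs with arbitrary degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
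We consider the discrete-time SIR epidemic on a random graph with prescribed degrees, at or below the phase transition, without assumptions on the moments or tails of the degrees. The longest possible outbreak, which is the largest diameter of a component, lasts $2t_n+O_\P(h_n)$ days, where $t_n$ and $h_n$ are read off from the degree generating function. We find all of its limit laws when $h_n\to\infty$. At criticality we prove that the components converge in the Gromov--Hausdorff--Prokhorov sense if and only if a discrete Grey condition holds. The epidemic curves and centred durations of the large outbreaks converge even when it fails. For power-law degrees this answers questions of Conchon-Kerjan and Goldschmidt, and gives diameters of order $\log n\log\log n$ and $\log\log n$ when the variance is infinite. The proofs erase leaves until the whole graph has bounded complexity.
\end{abstract}

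\section{Introduction}

A disease is introduced at one vertex $v$ of a contact network. Each infected individual passes it to all susceptible neighbours on the next day and is immune from then on. The people who fall ill on day $t$ are those at distance $t$ from $v$, so the outbreak lasts
\[
D(v)=\max\{\dist(v,w): w\text{ in the component of }v\}
\]
days. The longest outbreak that the network can carry lasts $D_n=\max_vD(v)$ days. This is the largest diameter of a component. We take the network to be a random graph with given degrees. A configuration model whose edges are deleted independently is again a configuration model given its degrees \cite{F}, so this also covers contacts that transmit at random.

Clancy \cite{C} studied this epidemic for critical i.i.d.\ power-law degrees of finite variance. He showed that the epidemic curves of the large outbreaks converge to Lamperti transforms of excursions. His general theorem needs the components to converge in the Gromov--Hausdorff--Prokhorov (GHP) topology, a hypothesis which he notes is hard to check. For the configuration model it has been verified under moment or power-law assumptions \cite{BS,CKG,BDHS2}.

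This leaves two questions. For which degree sequences do the critical components converge? And how long does the epidemic last, whether or not they converge? We answer both. The answers depend on a single number, the time that the associated branching process needs to die out from a small population.

\subsection{Weak convergence results}

Let $d_1\ge\dots\ge d_n\ge1$ be degrees, depending on $n$, with even sum $\ell$. Let $n_1$ be the number of degrees equal to one. The graph $G_n$ is either the configuration model, obtained by pairing the $\ell$ half-edges uniformly, or a uniform simple graph with these degrees. All results hold for both, with the same limits. Put
\[
F(p)=\frac1\ell\sum_i d_i\bigl(1-(1-p)^{d_i-1}\bigr),\qquad \varphi(p)=p-F(p),\qquad \nu=F'(0)=\frac1\ell\sum_id_i(d_i-1).
\]
Let $v_0=1$ and $v_{t+1}=F(v_t)$. Then $v_t$ is the probability that the branching process approximating the epidemic survives for $t$ generations, and $\nu$ is its mean.

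The function $\varphi$ is convex, with $\varphi(0)=0$ and $\varphi(1)=n_1/\ell$. If $n_1\geq 1$, there is therefore a unique $p_n\in(0,1]$ with $\ell p_n\varphi(p_n)=1$. Define
\[
b_n=\ell p_n,\qquad h_n=\ell p_n^2,\qquad t_n(A)=\min\{t: v_t\le Ap_n\}\quad(A\ge1),\qquad t_n=t_n(1).
\]
Here $b_n$ will be the unit of population and $h_n\ge1$ the unit of time. Our standing assumption is
\begin{equation}\label{H}
n_1\to\infty,\qquad \lambda_n:=h_n(\nu-1)\le C_0\quad\text{for some constant }C_0\ge0.
\end{equation}
The second condition excludes graphs beyond the critical window. It holds whenever $\nu\le1$. For a converging degree distribution with converging third moment, not concentrated on $\{1,2\}$, it reads $\nu\le1+O(n^{-1/3})$.

We call the degrees \emph{convergent} if \eqref{H} holds, $h_n\to\infty$, and
\begin{equation}\label{R}
\lambda_n\to\lambda,\qquad p_nd_i\to\theta_i\ \ (i\ge1),\qquad p_n^3\sum_id_i(d_i-1)(d_i-2)\to\kappa+\sum_i\theta_i^3<\infty.
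\end{equation}
If \eqref{H} holds and $h_n\to\infty$, then every subsequence has a convergent subsequence (Lemma \ref{lem:mech}). So \eqref{R} only names the limit. To the parameters $(\lambda,\kappa,\theta)$ we attach the function
\[
\psi(u)=-\lambda u+\frac{\kappa u^2}2+\sum_i\theta_i\bigl(e^{-\theta_iu}-1+\theta_iu\bigr).
\]

\begin{thm}\label{thm:diam}
Under \eqref{H}, the sequence $(D_n-2t_n)/h_n$ is tight. If the degrees are convergent, then
\[
\frac{D_n-2t_n}{h_n}\Longrightarrow\Delta,
\]
where $\Delta$ is a non-constant random variable, given by \eqref{Delta}, whose law depends only on $(\lambda,\kappa,\theta)$. If $\kappa=\theta_1=0$, then $\P(\Delta\le x)=\exp(-e^{-x}/2)$.
\end{thm}

When $h_n$ is bounded, the theorem determines the diameter up to $O_\P(1)$. The case $\kappa=\theta_1=0$ is the barely subcritical phase.

\subsection{Macroscopic outbreaks and continuum graphs}

We call convergent degrees \emph{critical} if $\kappa>0$ or $\sum_i\theta_i^2=\infty$. Equivalently, $\psi(u)/u\to\infty$. These are the parameters of the eternal multiplicative coalescents of Aldous and Limic \cite{AL}. Record the epidemic curve from the source $v$ as the measure
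\[
Z_v=\frac1{b_n}\sum_{w:\ \dist(v,w)<\infty}\delta_{\dist(v,w)/h_n}.
\]
Its total mass $|Z_v|$ is the rescaled size of the outbreak. The next theorem describes the outbreaks from all sources together. The weight $\chi$ discards those that are not macroscopic.

\begin{thm}\label{thm:curve}
Suppose that the degrees are critical. Let $\chi:[0,\infty)\to[0,1]$ be continuous and vanish near $0$. Then the random finite measures
\[
\Xi_n=\frac1{b_n}\sum_v\chi(|Z_v|)\,\delta_{(Z_v,\ (D(v)-t_n)/h_n)}
\]
converge in law for the weak topology. The limit depends only on $\chi$ and $(\lambda,\kappa,\theta)$.
\end{thm}

Thus nearly all cases occur within $O_\P(h_n)$ days, while the last case occurs on day $t_n+O_\P(h_n)$. The second time can be far larger than the first.

Let $\bG_n$ be the collection of all components of $G_n$, with distances divided by $h_n$ and mass $1/b_n$ on each vertex. We compare two collections by
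\[
d_\infty^{\GHP}\bigl((M_i),(M_i')\bigr)=\inf_\pi\sup_i d_{\GHP}(M_i,M'_{\pi(i)}),
\]
where $\pi$ runs over permutations and finite collections are padded with one-point spaces of mass zero. The distance $d_q^{\GHP}$ uses the $\ell^q$ norm in place of the supremum, and $d^{\GP}_\infty$ uses the Gromov--Prokhorov distance.

\begin{thm}\label{thm:ghp}
Suppose that the degrees are critical. Then $\bG_n$ converges in law for $d^{\GP}_\infty$. Moreover, the following are equivalent.
\begin{enumerate}
\item[(a)] $\lim_{A\to\infty}\limsup_{n\to\infty}t_n(A)/h_n=0$.
\item[(b)] $\bG_n$ converges in law for $d_\infty^{\GHP}$.
\item[(c)] The largest component, with distances divided by $h_n$, is tight for the Gromov--Hausdorff topology.
\end{enumerate}
The limits depend only on $(\lambda,\kappa,\theta)$. In (b), the measure has full support on every limiting component with more than one point.
\end{thm}

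Condition (a) is a discrete form of Grey's condition $\int^\infty du/\psi(u)<\infty$. It implies Grey's condition, but it cannot be decided from the limiting parameters.

\begin{remark}
Take $r$ vertices of degree $k$, and $rk(k-2)$ vertices of each of the degrees one and two, with $r,k\to\infty$. Then $\nu=1$, $\varphi(p)\asymp\min(kp^2,p)$ and $\varphi(p)\le p/3$. Hence $h_n\asymp r^{1/3}$ and $t_n(A)\asymp\log k+h_n/A$. The parameters are always Brownian, with $\psi(u)=u^2$. Yet GHP convergence holds exactly when $\log k=o(r^{1/3})$.
\end{remark}

For power laws we obtain the following. As in \cite{C}, the degree exponent is $\alpha+2$.

\begin{cor}\label{cor}
Let $\alpha\in(0,2)$. Suppose that $d_1\to\infty$, $d_1^2=O(\ell)$, $|\sum_id_i(d_i-2)|=O(d_1^2)$, and
\begin{equation}\label{P}
\#\{i:d_i\ge k\}\asymp(d_1/k)^{\alpha+1}\qquad\text{uniformly for }2\le k\le d_1.
\end{equation}
\begin{enumerate}
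\item If $\alpha<1$, then $D_n=2\log\log n/\log(1/\alpha)+O_\P(1)$.
\item If $\alpha=1$, then $D_n=2t_n+O_\P(\log n)$ and $t_n\asymp\log n\log\log n$.
\item If $\alpha>1$, then $h_n\asymp n^{(\alpha-1)/(\alpha+1)}$ and condition (a) holds. For convergent degrees, $\bG_n$ converges in law for $d_q^{\GHP}$ if and only if $q>(\alpha+1)/(\alpha-1)$.
\end{enumerate}
For the i.i.d.\ degrees of \cite{CKG,C}, where $\P(d=k)\sim ck^{-\alpha-2}$, $\alpha\in(1,2)$ and $\E[d(d-2)]=0$, the rescaled components in decreasing order of size converge to the stable graph in the distance $(\sum_id_{\GHP}(M_i,M_i')^q)^{1/q}$ for exactly these $q$. In particular $n^{-(\alpha-1)/(\alpha+1)}D_n$ converges to the diameter of the stable graph.
\end{cor}

\subsection{Relation to other works and proof structure}

For the Erd\H{o}s--R\'enyi graph, the Gumbel law for the subcritical diameter is due to {\L}uczak \cite{L}. The critical diameter was estimated by Nachmias and Peres \cite{NP}, and the metric scaling limit was found by Addario-Berry, Broutin and Goldschmidt \cite{ABG}. Fernholz and Ramachandran \cite{FR} gave first-order asymptotics for the diameter with a fixed, non-critical degree distribution.

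For critical graphs with given degrees, GHP convergence was proved by Bhamidi and Sen \cite{BS} under a third moment condition, and by Conchon-Kerjan and Goldschmidt \cite{CKG} for i.i.d.\ power laws. The latter authors ask for convergence in an $\ell^q$ sense and for convergence of the diameter of the whole graph. Corollary \ref{cor} gives both. Bhamidi, Dhara, van der Hofstad and Sen \cite{BDHS1,BDHS2} treat critical percolation with heavy tails. They obtain GHP convergence from a power-law lower bound on the degrees at every scale. For critical percolation with $\alpha<1$, Dhara, van der Hofstad and van Leeuwaarden \cite{DHL} prove the bound $O_\P(\log n)$ on the diameter.

Conditions of the type (a) originate in the work of Duquesne and Le Gall \cite{DL} on Galton--Watson forests. Broutin, Duquesne and Wang \cite{BDW} prove convergence of multiplicative graphs under such a condition. Blanc-Renaudie \cite{B1,B2} proves Gromov--Prokhorov limits for trees and connected multigraphs with given degrees and surplus, and GHP limits under a related sufficient condition. These are the closest precedents for the convergence statements in Theorem \ref{thm:ghp}. We add the exact criterion in terms of the degrees of the whole graph, control of all components at once, and limit laws for durations without compactness.

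Our proof does not explore the components from their roots. It erases the leaves of the entire graph, one generation at a time. After about $t_n(A)$ rounds only about $A^2h_n/2$ edges and $A\psi(A)$ leaves remain, and the remaining graph has an explicit limit. Erasing a tree from its leaves goes back to Neveu \cite{N}, and was developed for real trees in \cite{EPW,DW}. The random labels with which we drive the erasure are those of Janson and Luczak's analysis of the $k$-core \cite{JL}. The description of edge lengths by urns is in the spirit of \cite{ABG2}. The two main new steps are a linear equation for the number of leaves in which vertices of degree two do not appear, and a telescoping estimate for the number of rounds.

Section \ref{sec:gen} states the results on erasure. After the preliminaries in Section \ref{sec:pre}, they are proved in Section \ref{sec:proofs}. Section \ref{sec:cm} deduces the theorems above.

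\section{General Results on Leaf Erasure}\label{sec:gen}

From now on \eqref{H} is assumed and $G_n$ is the configuration model. Simple graphs are dealt with in Section \ref{sec:simple}. We write
\[
\Lambda(p)=\ell p\varphi(p),\qquad \psi_n(u)=b_n\varphi(up_n),\qquad\text{so that}\quad\Lambda(up_n)=u\psi_n(u).
\]

\subsection{The erasure process}

Fix $m\ge0$ and \emph{mark} each vertex independently with probability $m/b_n$. Marks will serve to sample the mass measure. A \emph{leaf} is an unmarked vertex whose current degree is one. Leaves wait in a first-in first-out queue. In each step we erase the edge at the first leaf and discard isolated vertices.

The initial leaves have generation $0$. A leaf created by erasing a leaf of generation $t$ has generation $t+1$. Round $t+1$ erases the edges at the leaves of generation $t$, and $G^{(t)}$ is the graph after $t$ rounds. The process stops when there is no leaf. We call what then remains the \emph{hull} $\HH$. The following facts are immediate by induction.
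\begin{itemize}
\item Distances between surviving vertices never change.
\item For $s\le t$, a component of $G^{(s)}$ either lies within distance $t-s$ of $G^{(t)}$, or has disappeared and has diameter at most $2(t-s)$.
\item A leaf of generation $t$ is the root of an erased pendant tree of height at least $t$.
\end{itemize}

We reveal the pairing as we erase. Give the half-edges independent uniform labels in $(0,1)$ and let a \emph{level} $p$ decrease from $1$. The label of the half-edge at the first leaf is ignored. When $p$ reaches the largest label among the other unpaired half-edges, we pair these two half-edges and erase the edge. Given the past, the remaining labels in use are independent and uniform on $(0,p)$. So partners are uniform, and at any stopping time the remaining graph is a configuration model on the remaining degrees. The half-edges of the hull are paired uniformly at the end.

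Let $N(p)$ and $L(p)$ be the numbers of unpaired half-edges and of leaves at level $p$. Let $N_t$ and $L_t$ be their values after $t$ rounds. Let $G(A)$ be the graph at level $Ap_n$. If the process is still running there, let $T(A)$ be the number of completed rounds. Then $G^{(T(A)+1)}\subset G(A)\subset G^{(T(A))}$. Writing $\diam$ for the largest diameter of a component, we get
\begin{equation}\label{sandwich}
\dist(x,x')+2T(A)\le D_n\le\diam G(A)+2T(A)+2
\end{equation}
for any two distinct leaves $x,x'$ in one component of $G(A)$.

\begin{prop}\label{prop:clock}
There is a constant $C$, depending only on $C_0$, with the following property. Let $8\le A\le1/p_n$ and $\eps=(1/A+m/\psi_n(A))^{1/2}\le1/16$. With probability at least $1-C\eps$:
\begin{enumerate}
\item[(i)] $\Lambda(p)/2\le L(p)\le2\Lambda(p)$ and $|N(p)/(\ell p^2)-1|\le\eps$ for all $p\ge Ap_n/8$;
\item[(ii)] $|\sqrt{N_t/\ell}-v_t|\le\eps\max(v_t,Ap_n/2)$ for all $t\le t_n(A/2)$;
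\item[(iii)] $t_n((1+4\eps)A)-1\le T(A)<t_n((1-4\eps)A)$;
\item[(iv)] at least $\Lambda(Ap_n)/C$ components of $G_n$, each of diameter greater than $2T(A)$, disappear between the levels $Ap_n$ and $Ap_n/2$.
\end{enumerate}
\end{prop}

\subsection{The limiting graphs}

The \emph{state} at level $up_n$ consists of $L$, the multiset of degrees of the marked vertices, and the multiset of degrees of the unmarked vertices of degree at least three. As $u$ decreases, the state is a Markov chain whose rates do not depend on $n$:
\begin{itemize}
\item Each half-edge at a listed vertex is deleted at rate $du/u$, and $L$ then decreases by one. An unmarked vertex is dropped at degree two and a marked one at degree zero.
\item At rate $(L-1)\,du/u$ two leaves are paired, and $L$ decreases by two.
\end{itemize}
Pairing a leaf with an unmarked vertex of degree two does not change the state. We merge all states with $L=0$ into one absorbing state.

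Given $(\lambda,\kappa,\theta)$, start this chain at $u=U$ from the following independent ingredients. For each $i$ take a vertex of degree Poisson$(\theta_iU)$, kept if its degree is at least three. Add Poisson$(\kappa U^3/6)$ vertices of degree three and Poisson$(mU)$ marked vertices of degree one. Let $L$ be the least integer $\ge U\psi(U)$ that makes the total degree even. We will see that the law of the state at $u=A$ converges as $U\to\infty$.

Take a state with this limiting law and pair its half-edges uniformly, obtaining $J$ edges, say. Split a total length $A^2/2$ into $J+1$ parts according to the Dirichlet$(1,\dots,1,\frac12)$ law. Use the first $J$ parts as edge lengths. Split the last part into isolated circles according to the Poisson--Dirichlet$(\frac12)$ law. Put mass $1/m$ on each marked vertex, and call the resulting collection of spaces $\GG(A,m)$.

Let $\bG_n(A,m)$ be the collection of components of $G(A)$, with distances divided by $h_n$ and mass $1/m$ on each mark. Both collections are taken to be empty when $L=0$.

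\begin{prop}\label{prop:limit}
For convergent degrees and fixed $A\ge1$, $m\ge0$, the law of $\GG(A,m)$ is well defined, and $\bG_n(A,m)\Longrightarrow\GG(A,m)$ for $d^{\GHP}_\infty$. The graph obtained by suppressing unmarked vertices of degree two, and its rescaled edge lengths, converge jointly with it.
\end{prop}

The variable in Theorem \ref{thm:diam} is the limit in law
\begin{equation}\label{Delta}
\Delta=\lim_{A\to\infty}\Bigl(\diam\GG(A,0)-2\int_1^A\frac{du}{\psi(u)}\Bigr).
\end{equation}
The limits in Theorem \ref{thm:ghp} are the limits in law of $\GG(A,m)$ as first $A\to\infty$ and then $m\to\infty$.

\section{Preliminaries}\label{sec:pre}

\subsection{The branching mechanism}

Until the end of Section \ref{sec:clock}, the constants implied by $\lesssim$ depend only on $C_0$. Let $\xi$ equal $d_i-1$ with probability $d_i/\ell$, and put
\[
\varphi_0(p)=\varphi(p)+(\nu-1)p=\E\bigl[(1-p)^\xi-1+\xi p\bigr]=\E\bigl[(\Bin(\xi,p)-1)_+\bigr].
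\]

\begin{lem}\label{lem:mech}
For $p_n\le p\le q\le1$ and $u=p/p_n$,
\begin{equation}\label{doubling}
\Lambda(p)\ge u^2,\qquad\varphi_0(p)\lesssim\varphi(p),\qquad0\le p\Lambda'(p)\lesssim\Lambda(p),\qquad\Lambda(q)\lesssim(q/p)^3\Lambda(p).
\end{equation}
Also $p_n\to0$, and for $1\le A\le A'$,
\begin{equation}\label{tlog}
0\le t_n(A)-t_n(A')\le h_n\log(A'/A)+1.
\end{equation}
If $h_n\to\infty$, every subsequence has a convergent subsequence. For convergent degrees, $\psi_n\to\psi$ locally uniformly and
\begin{equation}\label{euler}
\frac{t_n-t_n(A)}{h_n}\longrightarrow\int_1^A\frac{du}{\psi(u)}.
\end{equation}
\end{lem}

\begin{proof}
By convexity $\varphi(p)/p$ is nondecreasing. It is at most $1$ and equals $1/h_n$ at $p_n$. This gives $h_n\ge1$ and $\Lambda(p)\ge u^2$. It also gives $v_{t+1}\le(1-1/h_n)v_t$ while $v_t\ge p_n$, and hence \eqref{tlog}. By \eqref{H}, $(\nu-1)p\le C_0\varphi(p)$, so $\varphi_0(p)\le(1+C_0)\varphi(p)$.

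The derivative $\varphi_0'$ is concave and vanishes at $0$. Therefore $p\varphi_0'\le2\varphi_0$, and $\varphi_0(p)/p^2$ is nonincreasing. It follows that $p\varphi'\le\varphi_0+\varphi$ and
\[
\varphi(q)\le(q/p)^2\bigl(\varphi_0(p)+(1-\nu)_+p\bigr)\lesssim(q/p)^2\varphi(p).
\]
This proves \eqref{doubling}. In particular $n_1=\Lambda(1)\lesssim p_n^{-3}$, so $p_n\to0$.

Next,
\[
\psi_n(u)+\lambda_nu=\sum_ip_nd_i\bigl[(1-up_n)^{d_i-1}-1+(d_i-1)up_n\bigr].
\]
The terms are nonnegative, and at $u=1$ their sum is $1+\lambda_n\le1+C_0$. So $\lambda_n\geq-1$ and $p_nd_1$ is bounded. At $u=1$ the $i$th term is then of order $p_n^3d_i(d_i-1)(d_i-2)$, so all the sequences in \eqref{R} are bounded. For general $u$ the $i$th term is $\frac12u^2p_n^3d_i(d_i-1)(d_i-2)(1+O(up_nd_i))$. Treating the first $k$ terms separately and letting $k\to\infty$ gives $\psi_n\to\psi$.

Finally, $v_t/p_n$ is the Euler scheme with step $1/h_n$ for $u'=-\psi_n(u)$. Since $F$ is nondecreasing, its value at time $t_n(A)$ lies in $[A-\psi_n(A)/h_n,A]$. This gives \eqref{euler}.
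\end{proof}

\subsection{Convergence of metric spaces}

The GHP distance is a complete separable metric on compact metric spaces with a finite measure \cite{ABGM}. The Gromov--Prokhorov distance has the same properties on complete separable spaces with a finite measure \cite{GPW}. Sequences of spaces tending to the trivial space therefore form a complete separable space under the supremum distance. Permutations act by isometries, so $d_\infty^{\GHP}$ and $d_\infty^{\GP}$ are complete and separable once collections at distance zero are identified. On finite measures on $[0,\infty)$ we use the L\'evy metric.

All our limits are obtained from the following observation. Let $X_n$ be random elements of a complete separable space. Suppose that for every $\eta>0$ there is a law $\mu_\eta$ within Prokhorov distance $\eta$ of the law of $X_n$ for all large $n$. Then the laws of $X_n$ form a Cauchy sequence, and they converge to $\lim_{\eta\to0}\mu_\eta$. We call this the \emph{approximation principle}. We say that an event depending on $n$ and $A$ holds \emph{eventually} if its probability satisfies $\lim_{A\to\infty}\liminf_{n\to\infty}\P=1$.

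\subsection{Vertices of degree two}

\begin{lem}\label{lem:urn}
Fix some vertices with $2J>0$ half-edges in all, add $r$ vertices of degree two, and pair uniformly. Suppressing the added vertices leaves a uniform pairing of the $2J$ half-edges, which we call the kernel, and some isolated cycles. The lengths are independent of the kernel.

As $r\to\infty$, the lengths of the kernel edges and the total length of the cycles, divided by $r$, converge to a Dirichlet$(1,\dots,1,\frac12)$ vector. The cycles split their share according to an independent Poisson--Dirichlet$(\frac12)$ sequence. The probability that the graph is simple tends to $e^{-3/4}$, and conditioning on this event does not change the limit.
\end{lem}

\begin{proof}
Insert the added vertices one at a time. If there are $k$ edges, the next vertex subdivides any given edge with probability $2/(2k+1)$ and forms an isolated loop with probability $1/(2k+1)$. The lengths thus follow a P\'olya urn with initial weights $(1,\dots,1,\frac12)$, and the cycles follow a Chinese restaurant process with parameter $\frac12$. This gives almost sure convergence to the stated limit.

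Condition on the kernel and the first $k$ insertions. The edges and cycles already present become long. By their factorial moments, the numbers of isolated cycles of lengths one and two converge to independent Poisson variables with means $\frac12$ and $\frac14$. So the conditional probability of simplicity tends to $e^{-3/4}$. The first $k$ insertions determine the limiting proportions up to an error that vanishes as $k\to\infty$, and the last claim follows.
\end{proof}

\section{Proofs of the Erasure Results}\label{sec:proofs}

\subsection{Counting leaves}

Let $\zeta$ be the level at which the process stops. Martingales below are indexed by decreasing level.

\begin{lem}\label{lem:count}
For $p=up_n\in[p_n,1]$,
\begin{align}
\E\sup_{q\in[p\vee\zeta,1]}\Bigl|\frac{N(q)}{\ell q^2}-1\Bigr|&\lesssim\frac1{u\sqrt{h_n}},\label{Nest}\\
\E\sup_{q\in[p,2p]\cap[\zeta,1]}|L(q)-\Lambda(q)|&\lesssim\Lambda(p)^{1/2}+mu.\label{Lest}
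\end{align}
\end{lem}

\begin{proof}
The process $N$ decreases by two at rate $(N-1)\,dq/q$. So $(N(q)-1)/q^2$, stopped at $\zeta$, is a martingale started at $\ell-1$. Its variance at $p$ is at most $4\ell\int_p^1q^{-3}dq\le2\ell/p^2$. Doob's inequality gives \eqref{Nest}.

Let $X_i(q)$ be the number of labels below $q$ at vertex $i$. Put
\[
B_0=\sum_i(X_i-2)_+,\qquad R_0=\sum_iX_i1_{[X_i\ge3]},\qquad B=\sum_{i\text{ unmarked}}(X_i-2)_++\sum_{i\text{ marked}}X_i,
\]
and $\beta=\E B_0$. For $q\ge p_n$,
\[
\beta(q)\le\E R_0(q)=\ell q\,\P(\Bin(\xi,q)\ge2)\le\ell q\varphi_0(q)\lesssim\Lambda(q).
\]
Moving one label across $q$ changes $B_0(q)$ and $R_0(q)$ by at most three, and only if its vertex has two other labels below $q$. By the Efron--Stein inequality, both variances are $\lesssim\E R_0(q)\lesssim\Lambda(q)$.

The process $B_0$ decreases by one at rate $R_0\,dq/q$. On $[p,2p\wedge1]$, write $B_0-\beta$ as the sum of its initial value, an integral of $R_0-\E R_0$, and a martingale with variance at most $\beta(2p\wedge1)$. Also, $B-B_0$ lies between zero and the number of labels below $q$ at marked vertices, which has mean $mq/p_n$. Hence
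\begin{equation}\label{Best}
\E\sup_{q\in[p,2p\wedge1]}|B(q)-\beta(q)|\lesssim\Lambda(p)^{1/2}+mu.
\end{equation}

While the process runs, a vertex that is marked or has $X_i\ge2$ has never been a leaf, and its degree is $X_i$. Every other vertex has degree at most one. So $Y=L-1-B$ changes only when two leaves are paired. It then decreases by two, and this happens at rate $(Y+B)\,dq/q$. Consequently, for $p\ge\zeta$,
\begin{equation}\label{linear}
\frac{Y(p)}{p^2}=Y(1)-2\int_p^1\frac{B(q)}{q^3}\,dq+M(p),
\end{equation}
where $M$ is a martingale stopped at $\zeta$, and $\E M(p)^2\le4\int_p^1\E[L(q);q>\zeta]\,q^{-5}dq$.

A direct computation gives
\[
\Lambda(p)-\beta(p)=\ell p^2-2\ell p+2\sum_i\bigl(1-(1-p)^{d_i}\bigr),
\]
whose derivative is $2\Lambda(p)/p$. Thus \eqref{linear} also holds with $(\Lambda-\beta,\beta,0)$ in place of $(Y,B,M)$. The two initial values differ by one plus twice the number $W$ of marks. Subtracting, for $p\ge\zeta$,
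\begin{equation}\label{Ldiff}
|L(p)-\Lambda(p)|\le2+2p^2W+|B(p)-\beta(p)|+2p^2\int_p^1\frac{|B(q)-\beta(q)|}{q^3}\,dq+p^2|M(p)|.
\end{equation}
We have $p^2\E W\le mu$. By \eqref{Best} and the last bound in \eqref{doubling}, all terms except the final one have mean $\lesssim\Lambda(p)^{1/2}+mu$.

Let $S$ be the supremum over $p\in[p_n,1]$ of $\E[L(p);p>\zeta]/(\Lambda(p)+mu)$, which is finite. By \eqref{doubling}, $p^4\E M(p)^2\lesssim S(\Lambda(p)+mu)$. Since $\Lambda(p)\ge1$, \eqref{Ldiff} gives $S\lesssim1+\sqrt S$, so $S\lesssim1$. Now take suprema in \eqref{Ldiff} and apply \eqref{Best} and Doob's inequality to obtain \eqref{Lest}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:clock}}\label{sec:clock}

For $p=up_n$ with $u\ge A/8$, the monotonicity of $\psi_n(u)/u$ and \eqref{doubling} give
\begin{equation}\label{relative}
\frac{\Lambda(p)^{1/2}+mu}{\Lambda(p)}\le\frac1u+\frac m{\psi_n(u)}\lesssim\frac{\eps^2A}u.
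\end{equation}
Apply Markov's inequality to \eqref{Lest} for $u=2^jA/8$, $j\ge0$, and sum. With probability $1-O(\eps^2)$ we have $|L-\Lambda|\le\Lambda/2$ on $[\zeta\vee Ap_n/8,1]$. As $L(\zeta)=0$, this forces $\zeta<Ap_n/8$. Together with \eqref{Nest} it proves (i).

For (ii), we first analyse one round. Condition on the past after round $t$, and write $N=N_t$, $L=L_t$ and $H=N-L$. Then $N_{t+1}$ is twice the number of pairs formed among the $H$ half-edges that are not at leaves. It also equals $N-2L$ plus twice the number of pairs formed among the other $L$.

The number of pairs formed within a set of $k$ half-edges has mean $k(k-1)/(2(N-1))$. Its second factorial moment is at most the square of its mean, so its variance is at most its mean. Hence $\E|N_{t+1}-H^2/N|\lesssim\min(L,H)/\sqrt N$. If $H>0$, division by $H/\sqrt N$ gives
\begin{equation}\label{oneround}
\E\bigl|\sqrt{N_{t+1}}-H/\sqrt N\bigr|\lesssim L/N.
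\end{equation}
This is trivially true if $H=0$.

Put $y_t=\sqrt{N_t/\ell}$. Since $F(y)=y-\Lambda(y)/(\ell y)$,
\begin{equation}\label{split}
|y_{t+1}-F(y_t)|\le\frac1{\sqrt\ell}\Bigl|\sqrt{N_{t+1}}-\frac{N_t-L_t}{\sqrt{N_t}}\Bigr|+\frac{|L_t-\Lambda(y_t)|}{\ell y_t}.
\end{equation}
Fix $t<t_n(A/2)$ and let $u=v_t/p_n>A/2$. Let $P_t\geq\zeta$ be the level at which round $t$ ends, with $P_0=1$. Let $\delta_t$ equal the left side of \eqref{split} if $|y_t-v_t|\le v_t/2$ and $P_t\in[v_t/4,4v_t]$, and zero otherwise. On the event (i), the first of these two conditions implies the second.

Restrict expectations to the event that both conditions hold, which is known after round $t$. By \eqref{Lest} and \eqref{relative}, $\E|L_t-\Lambda(P_t)|\lesssim\Lambda(v_t)\eps^2A/u$. In particular $\E L_t\lesssim\Lambda(v_t)$. By \eqref{Nest} and \eqref{doubling}, $\E|\Lambda(P_t)-\Lambda(y_t)|\lesssim\Lambda(v_t)/u$. Insert these bounds and \eqref{oneround} in \eqref{split}. Using $\ell^{-1/2}\le p_n$ and $\eps^2A\ge1$, we find
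\[
\E\delta_t\lesssim\eps^2Ap_n\frac{\varphi(v_t)}{v_t}=\eps^2Ap_n\frac{v_t-v_{t+1}}{v_t}.
\]

Let $w_t=\max(v_t,Ap_n/2)$ and $r_t=|y_t-v_t|/w_t$. The function $F$ is concave and nondecreasing with $F(0)=0$, so $|F(y)-F(v)|\le F(v)|y/v-1|$. In other words, $F$ does not increase relative errors. On the event (i), and as long as $r_t\le1/2$, we therefore have $r_{t+1}\le r_t+\delta_t/w_{t+1}$. Moreover
\[
\sum_{t<t_n(A/2)}\frac{v_t-v_{t+1}}{v_tw_{t+1}}\le\frac4{Ap_n},
\]
because the last term is at most $2/(Ap_n)$ and the others are $1/v_{t+1}-1/v_t$. So $\sum_t\delta_t/w_{t+1}$ has mean $O(\eps^2)$, and is at most $\eps$ with probability $1-O(\eps)$. Since $r_0=0$, (ii) follows by induction.

By (i), $\sqrt{N(Ap_n)/\ell}$ lies between $(1-\eps)Ap_n$ and $(1+\eps)Ap_n$. By (ii), $y_t$ is above this interval for $t<t_n((1+4\eps)A)$ and below it for $t=t_n((1-4\eps)A)$. This is (iii).

On the event (i), the compensator of the number of pairings of two leaves between levels $Ap_n$ and $Ap_n/2$ is at least $c\Lambda(Ap_n)\ge cA^2$. The count is a time-changed Poisson process, so it exceeds $c\Lambda(Ap_n)/2$ except with probability $O(A^{-2})$. Each such pairing erases the last edge of a tree component. Both ends of that edge have generation at least $T(A)$. This proves (iv). \qed

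\subsection{Proof of Proposition \ref{prop:limit}}

Fix $U$ and consider the independent variables $X_i(Up_n)\sim\Bin(d_i,Up_n)$. For fixed $i$ they converge to Poisson$(\theta_iU)$ variables. When $p_nd_i$ is small,
\[
\P(X_i=3)=\tfrac16U^3p_n^3d_i(d_i-1)(d_i-2)(1+O(Up_nd_i)),
\]
and $\P(X_i\ge4)$ is smaller by a factor $O(Up_nd_i)$. The expected number of marked vertices with $X_i=1$ is $mU(1-F(Up_n))\to mU$. The expected number with $X_i\ge2$ is at most $m\nu U^2p_n\to0$. By Poisson approximation, the two multisets of degrees defined by these variables converge in total variation to those used to start the chain at $U$.

We next show that the initial value of $L$ is forgotten. Choose a large $A_1\ge A$, and let $U>A_1$. By Proposition \ref{prop:clock}(i), with probability $1-O(A_1^{-1/2})$ we have $L(up_n)\ge u^2/2$ for all $u\ge A_1$. Let $L'$ be the number of leaves in the chain started at $U$. Couple the two chains so that they have the same multisets, and so that they share pairings of two leaves at rate $(L\wedge L'-1)\,du/u$.

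The difference $|L-L'|$ is even and decreases by two at rate $|L-L'|\,du/u$. So $|L-L'|/u^2$ is a nonnegative martingale until one chain stops. By \eqref{Lest} and \eqref{doubling}, its initial mean is $O(U^{-1/2})$ for large $n$. With probability $1-O(A_1^2U^{-1/2})$ it stays below $A_1^{-2}$. Then $L'$ stays positive down to $u=A_1$, and $L=L'$ there.

Letting $n$, $U$ and $A_1$ tend to infinity in this order shows that the state at level $Ap_n$ converges in total variation as $n\to\infty$, and that the chain started at $U$ has the same limit as $U\to\infty$. If the process is running at level $Ap_n$, then \eqref{Nest} shows that the number of unmarked vertices of degree two is $(A^2/2+o_\P(1))h_n$. Lemma \ref{lem:urn} completes the proof. \qed

\section{The Configuration Model}\label{sec:cm}

\subsection{Preliminaries: simple graphs, the hull and the marks}\label{sec:simple}

By \eqref{H}, $\sum_id_i^2=O(\ell)$. Janson \cite{J} showed that this and $\ell\to\infty$ imply that the configuration model is simple with probability bounded away from zero. Hence tightness, and all statements that hold with probability close to one, pass to uniform simple graphs.

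Erased edges are bridges, so $G_n$ is simple if and only if $G(A)$ is. For convergent degrees, Lemma \ref{lem:urn} then shows that the probability of simplicity tends to $e^{-3/4}$ and that Proposition \ref{prop:limit} holds after conditioning on it. Each limit below is determined by the laws of the $\GG(A,m)$, and so is the same in the two models.

Assume for the rest of this subsection that the degrees are convergent, and fix $m$. By Proposition \ref{prop:clock}(iii), \eqref{tlog} and \eqref{euler}, for every $\eta>0$ we eventually have
\begin{equation}\label{Tlimit}
\Bigl|\frac{t_n-T(A)}{h_n}-\int_1^A\frac{du}{\psi(u)}\Bigr|\le\eta.
\end{equation}
The hull is contained in every $G(A_0)$. So it has $O_\P(h_n)$ edges, and its vertices that are marked or have degree other than two have total degree $O_\P(1)$. Call a vertex of the hull a \emph{junction} if it meets an edge of $G(A)$ outside the hull. Such an edge leads into a pendant tree that contains a leaf of $G(A)$.

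\begin{lem}\label{lem:junction}
Suppose that the degrees are critical, and fix $k$ and $\eta>0$. Eventually, in each component of $\HH$ with at least $\eta h_n$ edges, every vertex has at least $k$ junctions within distance $\eta h_n$.
\end{lem}

\begin{proof}
The ball in question contains at least $\eta h_n-1$ edges of $\HH$. If it contains fewer than $k$ junctions, these edges form $O_\P(1)$ paths whose inner vertices are unmarked and have degree two in $G(A)$. This bound is uniform in $A$. It therefore suffices to prove that, in $\GG(A,m)$, the longest circle and the longest kernel edge belonging to the hull tend to zero in probability as $A\to\infty$.

Condition on the kernel. It determines which of its $J$ edges belong to the hull; say there are $j$ of them. Each kernel edge has mean length $s=A^2/(2J+1)$. With probability tending to one, $2J\ge L\ge A\psi(A)/2$, and then $s\le2A/\psi(A)\to0$. The circles have total mean length $s/2$.

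The total length of the $j$ edges has mean $js$ and second moment at most $2(js)^2$. By the Paley--Zygmund inequality it is at least $js/2$ with conditional probability at least $1/8$. The length of the hull is tight uniformly in $A$, so $js$ is tight. The conditional probability that one of the $j$ edges is longer than $x$ is at most $2js^2/x^2$, which tends to zero in probability.
\end{proof}

Call a mark \emph{linked} if its component in $G_n$ contains another mark. Linked marks belong to the hull, so their number is tight. Any two are separated by at least one kernel edge of $G(A_0)$. So, for small $\eta$, their components in the hull have at least $\eta h_n$ edges with probability close to one.

For a component $\CC$ of $G_n$ write $x_\CC=|\CC|/b_n$. Let $V_\delta$ be the union of the components with $x_\CC\ge\delta$.

\begin{lem}\label{lem:sample}
\begin{enumerate}
\item The sum $\sum_\CC x_\CC^2$ is tight. In particular $|V_\delta|/b_n$ is tight.
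\item The probability that a component outside $V_\delta$ has at least $3\delta m$ marks tends to zero as $n\to\infty$ and then $m\to\infty$.
\item Let $m=1$ and let $\mathcal E$ be a set of unordered pairs from $V_\delta$, determined by $G_n$. Given $G_n$, some pair in $\mathcal E$ consists of marks with probability at least $e^{-2|V_\delta|/b_n}|\mathcal E|/b_n^2$.
\item For critical degrees, $\liminf_n\P(V_\delta\ne\emptyset)>0$ for some $\delta>0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Take $m=1$. Given $G_n$, the numbers of marks in the components are independent binomial variables with means $x_\CC$. Since the number of linked marks is tight, so is $\max x_\CC$. A component with at least two vertices has two marks with probability at least $c\min(x_\CC^2,1)$, so the sum of these quantities is also tight. Components with one vertex contribute at most $n/b_n^2\le1/h_n$.

(2) For $k=\lceil3\delta m\rceil\ge2$ and $x_\CC<\delta$, the probability of at least $k$ marks is at most $(mx_\CC)^k/k!\le(x_\CC/\delta)^2(e/3)^k$. Now use (1).

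(3) Each pair is exactly the set of marks in $V_\delta$ with probability at least $b_n^{-2}(1-1/b_n)^{|V_\delta|}$, and these events are disjoint.

(4) Since $\kappa+\theta_1>0$, for large $A$ the graph $\GG(A,1)$ has three marks adjacent to one vertex with positive probability. Given $G_n$, the probability that three marks share a component is at most $\max x_\CC\sum x_\CC^2$. Use (1) again.
\end{proof}

\subsection{Proof of Theorem \ref{thm:diam}}

Take $m=0$. On the event in Proposition \ref{prop:clock}, the graph $G(A)$ has at most $A^2h_n$ edges, $T(A)\le t_n$, and $D_n>2T(A)\ge2t_n(2A)-2$. By \eqref{sandwich} and \eqref{tlog},
\[
-2h_n\log(2A)-4\le D_n-2t_n\le A^2h_n+2.
\]
This has probability at least $1-CA^{-1/2}$, which proves tightness.

Now let the degrees be convergent. We claim that for each $\eta>0$, eventually
\begin{equation}\label{claim}
D_n\ge\diam G(A)+2T(A)-2\eta h_n-2.
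\end{equation}
Given this, \eqref{sandwich}, \eqref{Tlimit}, Proposition \ref{prop:limit} and the approximation principle yield the convergence and the formula \eqref{Delta}.

Let $x,x'$ realise $\diam G(A)$. All edges at a vertex outside the hull are bridges. If such a vertex is not a leaf, it has a neighbour farther from any given vertex of its component. So each of $x,x'$ is a leaf or lies in the hull. If both are leaves, \eqref{claim} follows from \eqref{sandwich}. Fix $A_0$ so large that the event in Proposition \ref{prop:clock} for $A_0$ has probability close to one, and put $\tau=T(A_0)-T(A)$. On this event $D_n>2T(A_0)$.

Suppose first that the degrees are not critical. Then $\psi(u)=O(u)$, so by \eqref{Tlimit} the ratio $\tau/h_n$ eventually exceeds any constant. A vertex of the hull is within distance $A_0^2h_n+\tau+1$ of every vertex of its component in $G(A)$. On the other hand \eqref{sandwich} gives $\diam G(A)\ge2\tau-2$. So eventually both $x$ and $x'$ are leaves.

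Suppose next that the degrees are critical. Decrease $\eta$ so that, with probability close to one, all kernel edges of $G(A_0)$ are longer than $\eta h_n$. Assume that $x$ or $x'$ lies in a component of the hull. If this component has fewer than $\eta h_n$ edges, it is an isolated cycle of $G(A_0)$. Then $\diam G(A)\le2\tau+2+\eta h_n$, and \eqref{claim} follows from $D_n>2T(A_0)$. Otherwise apply Lemma \ref{lem:junction} with $k=2$. Replace in turn each endpoint in the hull by a leaf hanging from a junction within distance $\eta h_n$, avoiding the junction from which the other endpoint hangs. The distance decreases by at most $2\eta h_n$, and \eqref{sandwich} gives \eqref{claim}.

To see that $\Delta$ is not constant, take $A$ large. With probability bounded below, $T(A)\ge t_n(2A)-1$, $L(Ap_n)\geq2$, and the kernel has bounded size. Given such a past, with probability bounded below two leaves are joined by a kernel edge longer than $A^2h_n/4$. So $\P(\Delta\ge A^2/4-2\log(2A))>0$ for all large $A$.

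Finally let $\kappa=\theta_1=0$. Since $\psi(1)=1$, we have $\psi(u)=u$. By \eqref{Lest}, $\GG(A,0)$ consists of $A^2/2+O_\P(A)$ segments, together with circles of total length $O_\P(1)$. The segment lengths are independent standard exponential variables multiplied by a common factor $1+O_\P(1/A)$. Their maximum minus $\log(A^2/2)$ converges to a standard Gumbel variable. By \eqref{Delta}, $\Delta+\log2$ has this law. \qed

\subsection{Proof of Theorem \ref{thm:curve}}

Fix $m>0$. For a mark $v$, let $Z_v^m=m^{-1}\sum_w\delta_{\dist(v,w)/h_n}$, where $w$ runs over the other marks in its component. Put
\[
\Xi_n^m=\frac1m\sum_{v\text{ marked}}\chi(|Z_v^m|)\,\delta_{(Z^m_v,\ (D(v)-t_n)/h_n)}.
\]
Only linked marks contribute, and their mutual distances can be read in $G(A)$.

For a linked mark $v$, let $D_A(v)$ be the largest distance from $v$ within its component of $G(A)$. It is attained at a leaf or in the hull. In the second case, Lemma \ref{lem:junction} provides a leaf at distance at least $D_A(v)-\eta h_n$ from $v$. So for every $\eta>0$, eventually all linked marks satisfy
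\[
D_A(v)+T(A)-\eta h_n\le D(v)\le D_A(v)+T(A)+1.
\]
By \eqref{Tlimit}, Proposition \ref{prop:limit} and the approximation principle, $\Xi_n^m$ converges in law as $n\to\infty$. The limit depends only on $m$, $\chi$ and the parameters. It remains to show that $\Xi_n^m$ is close to $\Xi_n$ in probability when $n\to\infty$ and then $m\to\infty$.

Choose $\delta$ so that $\chi=0$ on $[0,3\delta]$. By Lemma \ref{lem:sample}(2), both sums can be restricted to $V_\delta$. For $m=1$, we have just seen that the variables $\dist(v,w)/h_n$ and $(D(v)-t_n)/h_n$ are tight, uniformly over distinct marks $v,w$ in a common component. Let $\eta>0$. By parts (1) and (3) of Lemma \ref{lem:sample}, there is a $K$ such that for large $n$, with probability at least $1-\eta$, we have $|V_\delta|\le Kb_n$ and all but $\eta b_n$ vertices $v\in V_\delta$ satisfy
\[
Z_v((K,\infty))\le\eta,\qquad|D(v)-t_n|\le Kh_n.
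\]
The corresponding points $(Z_v,(D(v)-t_n)/h_n)$ lie in finitely many fixed cells of diameter $O(\eta)$.

Condition on such a graph. The number of marks in a cell, divided by $m$, has as its mean the number of vertices in that cell divided by $b_n$. Its variance is at most $K/m$. The same holds for the exceptional vertices. Given also that $v$ is marked, Doob's inequality shows that
\[
\E\sup_{x\ge0}\bigl|Z_v^m([0,x])-Z_v([0,x])\bigr|\le2\sqrt{K/m}+1/b_n.
\]
These estimates and the continuity of $\chi$ give the required approximation. \qed

\subsection{Proof of Theorem \ref{thm:ghp}}

Write $G_0^{(t)}$ for the graph after $t$ rounds of erasure without marks. It is a function of $G_n$ and is contained in $G^{(t)}$.

\emph{Step 1: covering.} Fix $\eta,\delta>0$ and let $t=t_n(2A)-1$. We show that eventually all but $\eta b_n$ vertices of $V_\delta$ lie within distance $\eta h_n$ of $G_0^{(t)}$. Take $m=1$. By Lemma \ref{lem:junction}, eventually every linked mark has two junctions within distance $\eta h_n$. Each carries a pendant tree of $G_n$ of height greater than $T(A)\ge t$. So there is a path through both junctions that extends more than $t$ edges beyond each. A round of erasure removes at most one edge from each end of a path, so the junctions belong to $G_0^{(t)}$. The assertion now follows from parts (1) and (3) of Lemma \ref{lem:sample}.

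By Proposition \ref{prop:clock}(ii), $G_0^{(t)}$ eventually has $O(A^2h_n)$ edges. Its intersection with each component of $G_n$ is connected, and $V_\delta$ contains $O_\P(1)$ components. Hence there is a $K$ such that for large $n$, with probability at least $1-\eta$, all but $\eta b_n$ vertices of $V_\delta$ can be divided into $K$ cells of diameter at most $4\eta h_n$. The cells can be chosen as functions of $G_n$.

\emph{Step 2: Gromov--Prokhorov convergence, and (a) implies (b).} Let $m$ be large, and apply the law of large numbers to the marks in these cells and in the remainder. With probability close to one, on each component in $V_\delta$ the counting measure divided by $b_n$ is within Prokhorov distance $O(\eta)$ of the measure giving mass $1/m$ to each mark. On every other component both measures have mass at most $3\delta$, by Lemma \ref{lem:sample}(2).

The graph $G(A)$ is isometrically embedded in $G_n$ and contains all linked marks. So $d^{\GP}_\infty(\bG_n,\bG_n(A,m))=O(\eta+\delta+1/m)$ with probability close to one when $A$ is large. For $d_\infty^{\GHP}$ there is an additional error of at most $2(T(A)+1)/h_n$. Under (a) this error is eventually small, because $T(A)<t_n(A/2)$. Proposition \ref{prop:limit} and the approximation principle give both convergence statements.

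\emph{Step 3: (b) implies (c), and (c) implies (a).} The first implication is clear. Suppose that (a) fails. By monotonicity in $A$, there is a $\gamma>0$ with $\limsup_nt_n(A)/h_n>2\gamma$ for every $A$. Take $m=1$. By Lemma \ref{lem:sample}(4), for large $n$ the largest component has two marks with probability at least some $c>0$.

Given $k$, choose $A$ large. By Lemma \ref{lem:junction} and Proposition \ref{prop:clock}(iii), for infinitely many $n$ and with probability at least $c/2$, this component contains $k$ leaves of $G(A)$ and $T(A)\ge\gamma h_n$. The erased trees at these leaves are disjoint and pendant. They contain $k$ vertices at mutual distances at least $2\gamma h_n$. As $k$ is arbitrary, (c) fails.

\emph{Step 4: full support.} Assume (a). It suffices to prove that for every $\gamma>0$,
\begin{equation}\label{mass}
\lim_{\delta\to0}\limsup_n\P\left(\begin{array}{c}\text{a component of diameter at least $7\gamma h_n$ contains}\\ \text{a ball of radius $5\gamma h_n$ with fewer than $\delta b_n$ vertices}\end{array}\right)=0.
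\end{equation}
Choose $A_0$ large, so that in particular $t_0=t_n(A_0)\le\gamma h_n$ for large $n$. By Proposition \ref{prop:clock}(iii) at $2A_0$, with probability close to one $G_0^{(t_0)}$ has a bounded number of vertices of degree at least three.

Fix a small $\eta$, let $A$ be large, and now take $m=\eta\psi(A)$. The event in Proposition \ref{prop:clock} has probability $1-O(\sqrt\eta)$. On it $T(A)<t_0$, so $G_0^{(t_0)}\subset G(A)$. The number of marks of degree one in $G(A)$ is as in the Poisson$(mA)$ approximation above. So, with probability close to one, at least a fraction $\eta/5$ of the vertices of degree one in $G(A)$ are marks.

By (a) and \eqref{euler}, $\int^\infty du/\psi(u)<\infty$. Since $u/\psi(u)$ is nonincreasing,
\[
\frac{A\log A}{2\psi(A)}\le\int_{\sqrt A}^A\frac{du}{\psi(u)}\longrightarrow0.
\]
Given a kernel with $J\ge A\psi(A)/4$ edges, the probability that some edge of $\GG(A,m)$ is longer than $x$ is at most
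\[
Je^{-xJ/A^2}\le(2A^2/x)\,e^{-x\psi(A)/(8A)}\longrightarrow0.
\]
The circles are short as well.

Every vertex in a component of $G_n$ of diameter at least $4\gamma h_n$ is within distance $\gamma h_n$ of the start of a path of length $\lfloor\gamma h_n\rfloor$ in $G_0^{(t_0)}$. When $A$ is large, this path passes through arbitrarily many branch points of $G(A)$. All but boundedly many of these have degree two in $G_0^{(t_0)}$, and so carry a pendant tree of $G(A)$ of height at most $t_0$. Thus, for any fixed $k$ and large $A$, with probability close to one every such vertex has within distance $3\gamma h_n$ at least $k$ vertices of degree one in $G(A)$.

Condition on the past at level $Ap_n$, and on $G(A)$ with the names of its vertices of degree one hidden. The marks among these vertices then form a uniform subset. Choose a maximal $\gamma h_n$-separated set in the components of $G(A)$ of diameter at least $4\gamma h_n$. By (b), with probability close to one it has at most $K$ points, where $K$ does not depend on $A$ or $m$. The conditional probability that one of them has no mark within distance $3\gamma h_n$ is at most $K(1-\eta/5)^k$. We choose $k$ to make this small, and then fix $A$.

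We have found a fixed $m$ such that, with probability close to one, every ball in \eqref{mass} contains a mark. But a ball determined by $G_n$ with fewer than $\delta b_n$ vertices contains a mark with probability at most $m\delta$. This proves \eqref{mass}. \qed

\subsection{Proof of Corollary \ref{cor}}

We have $n_1=\sum_{d_i\ge3}d_i(d_i-2)+O(d_1^2)$. By \eqref{P} and the assumption $d_1^2=O(\ell)$, it follows that $n_1\asymp n\asymp\ell$. This common order is $d_1^2$, $d_1^2\log d_1$ or $d_1^{\alpha+1}$ according as $\alpha<1$, $\alpha=1$ or $\alpha>1$. Also,
\[
\ell F(p)\asymp\sum_{d_i\ge2}d_i\min(1,d_ip),\qquad\ell\varphi_0(p)\asymp\sum_{d_i\ge3}d_i\min(d_ip,d_i^2p^2).
\]
Write $x=d_1p$. Summing over dyadic ranges of degrees gives, for $1\le x\le d_1$,
\[
\ell F(p)\asymp d_1x^\alpha\ \ (\alpha<1),\qquad\ell\varphi_0(p)\asymp d_1x\log(1+x)\ \ (\alpha=1),\qquad\ell\varphi_0(p)\asymp d_1x^\alpha\ \ (\alpha>1).
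\]
In each case $\Lambda(p)\ge cx^2$ for large $x$, and $\Lambda(p)=O(x^2)$ for $x\le1$. So $p_n\asymp1/d_1$, $h_n\asymp\ell/d_1^2$, and \eqref{H} holds.

If $\alpha<1$, then $h_n=O(1)$, and $x_t=d_1v_t$ satisfies $\log x_{t+1}=\alpha\log x_t+O(1)$ while $x_t\ge1$. It falls below a large constant after $\log\log n/\log(1/\alpha)+O(1)$ steps. Part (1) follows from \eqref{tlog} and Theorem \ref{thm:diam}.

If $\alpha=1$, then $h_n\asymp\log n$ and $\varphi(p)/p\asymp\log(2p/p_n)/h_n$ on $[p_n,1]$. The sequence $v_t/p_n$ spends $O(1+h_n/j)$ steps in $[2^{j-1},2^j]$. It spends at least $ch_n/j$ steps there when $j\le c\log n$. Summing over $j$ gives part (2).

If $\alpha>1$, then $\varphi(p)\asymp p^\alpha$ on $[p_n,1]$. Hence $v_t=O((1+t)^{-1/(\alpha-1)})$ for $t\le t_n$, and $\limsup_nt_n(A)/h_n=O(A^{1-\alpha})$. So (a) holds, and convergent degrees are critical. Put $q_*=(\alpha+1)/(\alpha-1)>2$, so that $h_n^{q_*}\asymp\ell$.

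Take $m=0$. On the event in Proposition \ref{prop:clock}, for $t<t_n(A/2)$,
\[
L_t=O(\Lambda(v_t))=O\bigl((h_n/(1+t))^{q_*}\bigr).
\]
A component of diameter greater than $3t$ either has a leaf after $t$ rounds or has more than $t$ edges in the hull. So there are at most $L_t+A^2h_n/(1+t)$ such components. Since $t_n(A/2)\asymp h_n$ and $D_n=O_\P(h_n)$, the sum $\sum_\CC(\diam\CC/h_n)^q$ is tight for every $q>q_*$. So is $\sum_\CC x_\CC^q$, by Lemma \ref{lem:sample}(1). Interpolation between $d^{\GHP}_\infty$ and an exponent in $(q_*,q)$ gives convergence for $d_q^{\GHP}$.

Conversely, apply Proposition \ref{prop:clock}(iii) and (iv) with $A=2^j$. For large $n$, with probability $1-O(2^{-j/2})$, we obtain at least $cA^{\alpha+1}$ components of diameter at least $cA^{1-\alpha}h_n$. Different $j$ give different components, and each $j$ contributes a constant to $\sum_\CC(\diam\CC/h_n)^{q_*}$. So this sum is not tight, and convergence fails for $q\le q_*$.

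For i.i.d.\ degrees we condition on the degrees. The constants in \eqref{P} are tight, by the representation of order statistics through sums of exponential variables. Also $d_1\asymp n^{1/(\alpha+1)}$ in probability, and $\sum_id_i(d_i-2)=O_\P(n^{2/(\alpha+1)})$ by the stable limit theorem. The preceding bounds and \eqref{mass} therefore apply along subsequences. They show that for $q>q_*$, the components after the $k$th largest have small $\ell^q$ norm as $n\to\infty$ and then $k\to\infty$. By \cite[Theorem 1.1]{CKG}, the ordered components, with distances divided by $n^{(\alpha-1)/(\alpha+1)}$ and masses by $n^{\alpha/(\alpha+1)}$, converge to the stable graph in the product GHP topology. The two statements together prove the last assertion. \qed

\section{Discussion}

The proof of part (3) of Corollary \ref{cor} uses only that $\varphi(p)\asymp p^\alpha$ on $[p_n,1]$. It therefore also applies with $\alpha=2$, as happens in the critical window with a finite third moment. There convergence holds for exactly the exponents $q>3$; the result of \cite{ABG} for the Erd\H{o}s--R\'enyi graph has $q=4$. Where an earlier theorem and Theorem \ref{thm:ghp} both apply, the limits agree, so the graphs $\GG(A,m)$ give a new construction of the known continuum random graphs.

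Several questions remain. We describe the limiting epidemic curves through $\GG(A,m)$ and obtain their convergence as measures. We do not prove convergence of the daily counts, which is done in \cite{C} for i.i.d.\ power laws. When $h_n$ is bounded we prove tightness of $D_n-2t_n$ but do not identify its subsequential limits. Finally, our results stop at the upper end of the critical window. Beyond it the hull no longer has bounded complexity, and distances within it contribute at leading order, as in the work of Riordan and Wormald \cite{RW} on the Erd\H{o}s--R\'enyi graph.

\end{document}
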